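\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Locally rigid polycyclic actions on tori]{Classification of locally rigid polycyclic actions by toral automorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

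\begin{abstract}
We give a necessary and sufficient condition for smooth local rigidity of an ergodic polycyclic action by toral automorphisms. The same condition applies to every finitely generated group with an ergodic normal polycyclic subgroup. Without ergodicity, we determine the polycyclic actions all of whose finite index subgroups are locally rigid; some of them are not ergodic. Rigidity is proved by a KAM scheme of high order, and non-rigidity by bending.
\end{abstract}
\maketitle

\section{Introduction and main result}

Throughout, $\cH$ is a finitely generated group acting on $\TT^N$ through a homomorphism $\alpha:\cH\to GL(N,\ZZ)$, which need not be injective. We write $\bar g=\alpha(g)$. The \emph{dual action} on $\ZZ^N\subset\QQ^N$ is $gv=(\bar g^{\mathsf T})^{-1}v$. The action is ergodic exactly when every nonzero dual orbit is infinite. As in \cite{W}, it is \emph{higher rank ergodic} if there are $A,B\in\alpha(\cH)$ with $A^iB^j$ ergodic for all $(i,j)\ne0$.

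\begin{definition}
We say that $\alpha$ is \emph{locally rigid} if it is $C^{\infty,l,\infty}$ locally rigid for some $l$. This means that every $C^\infty$ action which is close enough to $\alpha$ in $C^l$ on a finite generating set is $C^\infty$ conjugate to $\alpha$.
\end{definition}

Rigidity of higher rank abelian Anosov actions goes back to Katok and Spatzier \cite{KS}; the global theorem on tori is due to Rodriguez Hertz and Zhiren Wang \cite{RW}. Damjanovi\'c and Katok \cite{DK} introduced a KAM scheme which gives local rigidity of all higher rank ergodic abelian actions. Their theorem was extended to the Heisenberg group by Hu, Shi and Z.~J.~Wang \cite{HSW}, and to nilpotent groups by Z.~J.~Wang \cite{W}. A second theorem in \cite{W} concerns an ergodic automorphism together with unipotent automorphisms $A_i$ that commute with it, satisfy $(A_i-I)^2=0$, and have no common fixed vector.

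For solvable groups that are not nilpotent, the local results in \cite{WX,L,P} concern particular affine actions and need Diophantine conditions. Fisher's cohomological criterion \cite{F1} applies to all finitely presented groups, but it requires tame splittings. Tameness is a real difficulty when unipotent elements of higher step are present; see \cite{DFS}.

In this paper we remove both the nilpotency and the higher rank hypothesis, and find the exact condition for local rigidity. A rank-one factor is not by itself an obstruction. What matters is how its kernel acts on $\RR^N$.

\begin{definition}
A \emph{rank-one factor} of $\alpha$ is an epimorphism $\pi:\TT^N\to\TT^d$, $d\geq1$, such that some finite index subgroup of $\cH$ descends to $\TT^d$ and acts there through a cyclic group. Its \emph{kernel} is $K_\pi=\{g\in\cH:\pi\circ\bar g=\pi\}$.
\end{definition}

The relevant condition is:

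\smallskip
\noindent$(\mathfrak K)$ for every rank-one factor $\pi$, the group $K_\pi$ fixes no nonzero vector of $\RR^N$.

\subsection{Statement of the main results}
Every solvable subgroup of $GL(N,\ZZ)$ is polycyclic \cite{S}. So the first theorem covers all ergodic solvable groups of toral automorphisms.

\begin{theorem}\label{th:1}
Suppose that $\cH$ has a normal polycyclic subgroup which acts ergodically.
\begin{enumerate}
\item The action $\alpha$ is locally rigid if and only if $(\mathfrak K)$ holds and $H^1(\cH,\RR^N)=0$.
\item If $\alpha$ has no rank-one factor, then for some $l$ every $C^\infty$ action sufficiently $C^l$ close to $\alpha$ is $C^\infty$ conjugate to an affine action with linear part $\alpha$.
\end{enumerate}
\end{theorem}

The second theorem makes no assumption on the action.

\begin{theorem}\label{th:2}
Let $\cH$ be infinite and virtually polycyclic. The restrictions of $\alpha$ to all finite index subgroups are locally rigid if and only if every finite index subgroup $\cH'$ has the following two properties.
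\begin{enumerate}
\item[(a)] $H^1(\cH',\RR^N)=0$.
\item[(b)] Suppose $\cH'=K\rtimes\langle t\rangle$. Let $Z\subset\QQ^N$ and $E\subset\RR^N$ be the fixed spaces of $K$ for the dual action and for $\alpha$. If $t|_Z$ has an eigenvalue that is not a root of unity, then $E=0$. If $t|_Z$ has infinite order, then $\bar t|_E$ has no eigenvalue of modulus one.
\end{enumerate}
\end{theorem}

Both rigidity theorems of \cite{W} are contained in the following corollary.

\begin{corollary}\label{cor}
\begin{enumerate}
\item If $\cH$ is virtually polycyclic and $\alpha$ is higher rank ergodic, then all small perturbations of $\alpha$ are smoothly conjugate to affine actions. The action is locally rigid if and only if $H^1(\cH,\RR^N)=0$.
\item An ergodic nilpotent action is locally rigid if and only if it has no rank-one factor.
\item Let $A_1\in GL(N,\ZZ)$ be ergodic. Let $A_2,\dots,A_n\in GL(N,\ZZ)$ be unipotent, of any step, commuting with $A_1$, and without a common nonzero fixed vector. Then $\langle A_1,\dots,A_n\rangle$ is locally rigid.
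\end{enumerate}
\end{corollary}

Section \ref{s:proofs} contains three solvable examples. One is locally rigid and has a rank-one Anosov factor. One is higher rank ergodic and not locally rigid. One is locally rigid and not ergodic.

\begin{remark}
As in \cite{DK,W}, our $l$ depends on $\alpha$. We do not decide whether $l=1$ is enough.
\end{remark}

\section{Setting of the problem and the KAM scheme}\label{s:setting}

Let $\Lambda$ be a normal polycyclic subgroup of $\cH$. Sections \ref{s:setting}--\ref{s:KAM} prove rigidity in three cases at once:
\begin{enumerate}
\item[(I)] $\Lambda$ is ergodic, $(\mathfrak K)$ holds and $H^1(\cH,\RR^N)=0$;
\item[(II)] $\Lambda$ is ergodic and $\alpha$ has no rank-one factor;
\item[(III)] $\Lambda$ is infinite and of finite index, and (a), (b) hold for all finite index subgroups of $\cH$.
\end{enumerate}
We compare a perturbation $\widetilde\alpha$ with a reference action $\beta$. In cases (I) and (III), $\beta=\alpha$. In case (II), $\beta$ is any affine action with linear part $\alpha$, and all constants are independent of $\beta$.

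\smallskip
\noindent\textbf{Step 1}. \emph{The linearized equation.} Write $\widetilde\alpha(g)=(I+R_g)\circ\beta(g)$. For a vector field $\xi:\TT^N\to\RR^N$ put $g_*\xi=\bar g\,\xi\circ\beta(g)^{-1}$. The linearized equation for a conjugacy $I+\Omega$ is $R_s=\Omega-s_*\Omega$, where $s$ runs over the generators.

\smallskip
\noindent\textbf{Step 2}. \emph{The cocycle identity along long words.} Fix a frequency cutoff $T$. The map $g\mapsto R_g$ is almost a cocycle along all words of size polynomial in $T$ (Lemma \ref{le:word}). No presentation of $\cH$ is needed.

\smallskip
\noindent\textbf{Step 3}. \emph{An approximate solution.} We partition the frequencies according to their orbits. On each part we solve the equation for a suitable subgroup, and then pass to larger groups by normality (Sections \ref{s:out} and \ref{s:in}).

\smallskip
\noindent\textbf{Step 4}. \emph{The new error.} The solution is tame up to a term in an abelian group $\cA$ of shears. That term does not interact with itself, so it can be removed after the rest of the error has been reduced to a high order (Proposition \ref{po:step}).

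\smallskip
\noindent\textbf{Step 5}. \emph{Iteration.} The high order compensates for the lack of tameness.

\smallskip
The general scheme and the sums along dual orbits come from \cite{DK}. Polynomial growth of unipotent orbits was used in this context in \cite{W}. The passages between subgroups are quantitative forms of the inflation--restriction sequence.

\subsection{Some notation}
\begin{enumerate}
\item $S$ is a finite symmetric generating set. We will single out finitely many elements of $\cH$ and finitely many subgroups $G\subset\Lambda$, all depending only on $\alpha$. We take $S$ to contain these elements and a generating set of each such $G$.
\item $R_g$ is defined up to an integer constant, and for $s\in S$ we take the small representative. The $C^r$ norm is $\norm{\cdot}_r$, and $\norm R_r=\max_{s\in S}\norm{R_s}_r$.
\item $B_T=\{v\in\ZZ^N:\abs v\le T\}$ for the maximum norm. It has at most $(3T)^N$ points. The stabilizer of $v$ in $G$ is $G_v$, and $e_v(x)=e^{2\pi i\langle v,x\rangle}$.
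\item On Fourier coefficients $\phi:\ZZ^N\to\CC^N$, the operator $g_*$ becomes
\[
(g\phi)(v)=\omega(g,v)\,\bar g\,\phi(g^{-1}v),\qquad\abs{\omega(g,v)}=1.
\]
In cases (I) and (III), $\omega=1$.
\item $Q(g)$ is the largest $g$-invariant subspace of $\QQ^N$ on which all eigenvalues of $g$ are roots of unity.
\item A \emph{rank-one subspace} is a nonzero subspace $Z\subset\QQ^N$ on which a finite index subgroup of $\cH$ acts through a cyclic group. These are the spans of the characters of rank-one factors $\pi$, and $K_\pi$ is the pointwise stabilizer $K_Z$ of $Z$.
\item Constants $C$ and $\kappa>0$ depend only on $\alpha$ and on earlier constants. Constants $C_r$ may also depend on $r$.
\end{enumerate}

\subsection{Basic facts about polycyclic actions on the torus}
For the standard facts used here see \cite{S} and \cite[\S4.8, \S10]{B}. Replace $\Lambda$ by a characteristic subgroup of finite index such that $U=[\Lambda,\Lambda]$ is nilpotent, the Zariski closure of $\alpha(\Lambda)$ is connected, and $\bar g\equiv I\pmod 3$ on $\Lambda$. Then $\alpha(U)$ is unipotent. The only root of unity that can be an eigenvalue of $g\in\Lambda$ is $1$. In particular, each dual orbit of $g\in\Lambda$ is either infinite or a point.

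Fix a central series $1=U_0\subset U_1\subset\cdots\subset U$ with $U_j=\langle U_{j-1},t_j\rangle$. We use three facts on word length.
\begin{enumerate}
\item[(F1)] A word of length $n\geq1$ in $U$ has a matrix of norm at most $Cn^N$.
\item[(F2)] An element of $U$ of length $n$ in $\Lambda$ has length at most $C^n$ in $U$.
\item[(F3)] For $s\in S\cap U_{j-1}$ and $n\ge1$, the length of $t_j^{-n}st_j^n$ in $U_{j-1}$ is at most $Cn^C$.
\end{enumerate}
Fact (F1) is clear in a triangular basis. For (F2), since $\Lambda/U$ is abelian, the element is a product of $O(n^2)$ conjugates of finitely many elements of $U$ by words of length $O(n)$. Each letter of a conjugating word multiplies length in $U$ by at most $C$. Fact (F3) follows by induction on $i$ from $t_j^{-1}t_it_j\in t_iU_{i-1}$.

Set
\[
D=\bigcap_{g\in\Lambda}Q(g)=Q(a_1)\cap\dots\cap Q(a_m)
\]
for suitable $a_i\in\Lambda$. The space $D$ is $\cH$-invariant, and $\Lambda$ acts on it unipotently. By Kolchin's theorem $D=0$ in cases (I) and (II).

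The group $\Lambda$ fixes no nonzero vector of $\QQ^N/D$. It acts on $W=(\QQ^N/D)^U$ through an abelian group. Each weight of this action is nontrivial and has torsion-free image, so its kernel has infinite index. Choose $a\in\Lambda$ outside these finitely many kernels. Then no eigenvalue of $a|_W$ is a root of unity. Consequently,
\begin{equation}\label{e:a}
Uv=\{v\}\text{ and }v\notin D\quad\Longrightarrow\quad v\notin Q(a).
\end{equation}

If $G\lhd\Lambda$ and $\Lambda/G$ is nilpotent, then $\Lambda$ acts on $(\CC^N)^G$ through a Zariski connected nilpotent group. Hence
\begin{equation}\label{e:weights}
(\CC^N)^G=\bigoplus_\chi E_\chi,
\end{equation}
where the $\chi$ are characters of $\Lambda$ and $\chi(g)^{-1}\bar g$ is unipotent on $E_\chi$.

In cases (I) and (II) put $\cA=0$. In case (III) let $K_0$ be the kernel of the action of $\Lambda$ on $D$, and let $E_0=(\RR^N)^{K_0}$. Let $\cA$ be the space of smooth maps $\TT^N\to E_0$ whose frequencies lie in $D$. It is $\cH$-invariant, and $K_0$ acts trivially on it.

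\begin{lemma}\label{le:A}
In case \textup{(III)}, $\Lambda$ fixes no nonzero vector of $\RR^N$, and every element of $\cA$ is invariant under translations by $E_0$.
\end{lemma}
\begin{proof}
Some finite index subgroup of $\Lambda$ has the form $K\rtimes\langle t\rangle$ with $t$ of infinite order. Its first cohomology contains $H^1(\langle t\rangle,(\RR^N)^K)$. By (a), $\bar t-I$ is therefore surjective, hence injective, on $(\RR^N)^K$. This proves the first claim. So no weight in \eqref{e:weights} is trivial when $G=K_0$. As $\Lambda$ is unipotent on $D$, the invariant pairing of $D$ with $E_0$ vanishes.
\end{proof}

\begin{lemma}\label{le:two}
Fix an invertible matrix $L$. Let $p\le0\le q$, and let $x_p,\dots,x_q$ satisfy $\abs{x_p},\abs{x_q}\le\eta$ and $\abs{x_{j+1}-\omega_jLx_j}\le\eta$, where $\abs{\omega_j}=1$. Then $\abs{x_0}\le C(q-p+1)^C\eta$, with $C$ depending only on $L$.
\end{lemma}
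\begin{proof}
On the generalized eigenspaces with eigenvalues of modulus at most $1$, iterate forward from $p$. On the others, iterate backward from $q$.
\end{proof}

\begin{lemma}\label{le:nu}
Let a group $G$ act unipotently on a lattice, and let $v$ be a lattice vector not fixed by $G$. There is a nonzero homomorphism $\nu:G\to\ZZ$ with $\abs{\nu(g)}\le C\abs{gv-v}$, where $C$ is independent of $v$. If $G_v$ has finite index in $\ker\nu$, then $G_v=\ker\nu$.
\end{lemma}
\begin{proof}
Take a lattice basis in which $G$ is lower triangular. Let $i$ be the first coordinate that is not constant on $Gv$, and put $\nu(g)=(gv-v)_i$. This number is unchanged when $v$ is replaced by another point of $Gv$, so $\nu$ is a homomorphism. Finally, finite orbits of unipotent matrices are points.
\end{proof}

\section{Orbit growth for the dual action}

The first lemma is a variant of the estimates in \cite{K} and \cite[Lemma 4.3]{DK}.

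\begin{lemma}\label{le:growth}
Let $\ZZ^k$ act linearly on a lattice of rank at most $N$. There are a finite set $\Sigma\subset\ZZ^k\setminus0$ and $C,\kappa>0$ such that every lattice vector $v\ne0$ either lies in $Q(t)$ for some $t\in\Sigma$, or satisfies
\begin{equation}\label{e:growth}
\abs{\gamma v}\ge C^{-1}e^{\kappa\abs\gamma}\abs v^{-N}\qquad\text{for all }\gamma\in\ZZ^k.
\end{equation}
In particular, \eqref{e:growth} holds for the powers of one matrix $g$ whenever $v\notin Q(g)$.
\end{lemma}
\begin{proof}
Write the rational span as $\bigoplus V_i$, where all composition factors of $V_i$ are isomorphic to one number field $\mathbb F_i$, on which $\gamma$ acts as a unit $\chi_i(\gamma)$. Fix composition series. Let $J$ be the set of $i$ for which the component $v_i$ is nonzero. For $i\in J$, let $x_i\in\mathbb F_i\setminus0$ be the image of $v_i$ in the top factor of the smallest term containing it.

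The number $x_i$ has bounded denominator, and its conjugates are at most $C\abs v$ in modulus. Its norm is bounded below, so each conjugate has modulus at least $C^{-1}\abs v^{-N}$. Thus $\abs{\gamma v}\ge C^{-1}\abs{\iota\chi_i(\gamma)}\abs v^{-N}$ for every embedding $\iota:\mathbb F_i\to\CC$.

The homomorphism $\gamma\mapsto(\log\abs{\iota\chi_i(\gamma)})_{i\in J,\iota}$ has discrete image, and its coordinates add up to zero. If it is injective, \eqref{e:growth} follows. Otherwise put a nonzero element $t_J$ of its kernel in $\Sigma$. Then $v\in Q(t_J)$ by Kronecker's theorem.
\end{proof}

Call $j$ a \emph{jump} for $v$ if the orbits $t_j^nU_{j-1}v$, $n\in\ZZ$, are pairwise distinct. The set of jumps is constant on $U$-orbits. Their number is $h(U)-h(U_v)$, where $h$ is the Hirsch length, so it is constant on $\cH$-orbits. Partition
\[
\ZZ^N\setminus D=X_0\sqcup X_1\sqcup X_2
\]
according to whether there are no jumps, one jump, or at least two. The points of $X_0$ are fixed by $U$.

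\begin{lemma}\label{le:X1}
If $v\in X_1$, then $\abs{a^nuv}\ge C^{-1}e^{\kappa\abs n}\abs v^{-N}$ for all $u\in U$ and $n\in\ZZ$.
\end{lemma}
\begin{proof}
By Lemma \ref{le:nu}, $U_v$ is normal in $U$ with quotient $\ZZ$. A generator of the quotient acts as a single Jordan block on the span of the image of $Uv$ in $\QQ^N/D$. So this span meets $W$ in a line. Let $\pm p(v)$ be its primitive vectors for the image of $\ZZ^N$. Then $p(a^nuv)=\pm a^np(v)$.

Apply operators $s-1$, $s\in S\cap U$, to the image of $v$ for as long as the result can be kept nonzero. After fewer than $N$ steps we reach a nonzero lattice vector of the line. Hence $\abs{p(v)}\le C\abs v$ for every $v\in X_1$. Now apply Lemma \ref{le:growth} to $a|_W$.
\end{proof}

\begin{lemma}\label{le:X0}
There are a finite set $\Sigma\subset\cH$ and finitely many $a$-invariant rank-one subspaces $Z_i\not\subset Q(a)$ with the following property. Let $T\ge2$, and let $v\in X_0\cap B_T$ lie in no $Z_i$. Then there are $t\in\Sigma$ and $p<0<q$, with $q-p\le T^C$, such that
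\begin{enumerate}
\item the points $v_j=t^jv$, $p\le j\le q$, satisfy $\abs{v_j}\le T^C$ and $atv_j=tav_j$;
\item the $a$-orbits of $v_p$ and $v_q$ miss $B_T$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $V_0=(\QQ^N)^U$. Call $(g,V)$ \emph{admissible} if $V\subset V_0$ is a subspace, invariant under $a$ and $g$, on which they commute. Let $\mathcal N(g,V)$ consist of $D\cap V$ and of all vectors in $V$ fixed by some $a^ig^k$ with $k\ne0$.

Suppose first that $v\in V\setminus\mathcal N(g,V)$ for a fixed admissible pair. By \eqref{e:a}, the map $(i,k)\mapsto a^ig^kv$ is injective. Apply Lemma \ref{le:growth} to this $\ZZ^2$-action. If \eqref{e:growth} holds, take $t=g$ and $q=-p=\lceil C\log T\rceil$. Otherwise $v\in Q(t)$ for some $t=a^ig^k$ from a finite list, and $k\ne0$ by \eqref{e:a}. Then $\abs{t^jv}\le C(1+\abs j)^N\abs v$, and the $a$-orbits of the $t^jv$ are distinct. At most $(3T)^N$ of these orbits meet $B_T$, which gives $p$ and $q$. It remains to show that finitely many admissible pairs cover all $v$ outside finitely many rank-one subspaces.

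Suppose $v\in V\setminus D$ is fixed by $a^ig^k$. By \eqref{e:a}, $\lambda^i\mu^k=1$ for a joint eigenvalue $(\lambda,\mu)$ of $(a,g)$ with $\lambda$ not a root of unity. So only finitely many ratios $i/k$ occur. Thus $\mathcal N(g,V)$ is the union of $D\cap V$ and finitely many kernels $\ker(a^ig^k-1)|_V$, $k\neq0$. Any intersection of such sets is a finite intersection. By its \emph{components} we mean its maximal subspaces not contained in $D$. They are intersections of kernels as above, so they are $a$-invariant.

Let $P=\bigcap_{g\in\Lambda}\mathcal N(g,V_0)$. A vector $v\in V_0\setminus D$ lies in $P$ exactly when the abelian group $\Lambda/\Lambda_v$ has rank one. Hence $\cH$ permutes the components $V$ of $P$. Each $V$ is $\Lambda$-invariant, and $\Lambda|_V$ is a finitely generated abelian group of rank one. Such a group has finitely many automorphisms. Therefore a finite index subgroup $\cH_0\supset\Lambda$ preserves each $V$ and commutes with $a$ on it.

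For each $V$, the set $\bigcap_{g\in\cH_0}\mathcal N(g,V)$ is $\cH_0$-invariant. Let the $Z_i$ be the components of these sets. Finitely many admissible pairs cover the rest of $X_0$, and $Z_i\not\subset Q(a)$ by \eqref{e:a}.

The stabilizer of $Z_i$ in $\cH_0$ has finite index. In its image $G\subset GL(Z_i)$, the element $a$ is central and every element has a positive power in $\langle a\rangle$. So $G$ acts by conjugation on the lattice $\ZZ G\subset\operatorname{End}(Z_i)$ through a torsion group of integer matrices, which is finite. The center of $G$ thus has finite index. It is finitely generated and of rank one. Hence $G$ is virtually cyclic, and $Z_i$ is a rank-one subspace.
\end{proof}

In case (II) there are no $Z_i$. In the other cases $K_{Z_i}$ fixes no nonzero vector of $\RR^N$. This is $(\mathfrak K)$ in case (I), and it follows from (b) and $Z_i\not\subset Q(a)$ in case (III). We include in $S$ finitely many elements of each $K_{Z_i}$ with no common nonzero fixed vector.

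\section{Construction of the approximate solution outside $D$}\label{s:out}

Fix $T\ge2$ and $\Theta_0\in\cA$. Put $F_s=R_s-(\Theta_0-s_*\Theta_0)$, so that $F=R$ in cases (I) and (II). Let
\begin{equation}\label{e:delta}
\delta=\norm F_1\big(\norm R_1+\norm F_1\big)+\max_{s\in S}\sup_{\abs v>T}\abs{\widehat{R_s}(v)}+e^{-\sqrt T}\norm R_0 .
\end{equation}
We write $x\approx y$ if $\abs{x-y}\le T^C\delta$. For functions of $v$ this is meant uniformly on the set indicated. A number, a point or a ball is \emph{moderate} if its size is at most $T^C$. A statement ``at moderate points'' holds on $B_{T^{C'}}$ for each fixed $C'$, with constants depending on $C'$.

A word $s_1\cdots s_n$ in $S$ is moderate if $n$ and all the norms $\norm{\overline{s_1\cdots s_i}}$ are moderate. We then also call the element it represents moderate. Products and inverses of moderate elements are moderate. So are words of length $O(\log T)$, and, by (F1), words of moderate length in $U$.

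Let $c(g)$ be the restriction of $\widehat{R_g}$ to $\ZZ^N\setminus0$. For $s\in S$ we have $c(s)\approx0$ outside $B_T$.

\begin{lemma}\label{le:word}
For a moderate word,
\[
c(s_1\cdots s_n)\approx\sum_{i=1}^n s_1\cdots s_{i-1}\,c(s_i).
\]
Consequently, for moderate $g,h$ we have $c(g)\approx0$ outside a moderate ball, and
\begin{equation}\label{e:coc}
c(gh)\approx c(g)+g\,c(h).
\end{equation}
\end{lemma}
\begin{proof}
Put $\xi_i=(s_1\cdots s_{i-1})_*R_{s_i}$ and $f_i=(s_1\cdots s_{i-1})_*F_{s_i}$, so that $\xi_i-f_i\in\cA$. Up to an integer constant,
\[
I+R_{s_1\cdots s_n}=(I+\xi_1)\circ\dots\circ(I+\xi_n).
\]
The right side sends $x$ to $x+\sum\xi_i(x_i)$, where $x_i=x+\sum_{j>i}\xi_j(x_j)$. By Lemma \ref{le:A}, only the displacements $f_j(x_j)$ affect the value of $\xi_i-f_i$. Hence
\[
\abs{\xi_i(x_i)-\xi_i(x)}\le C\sum_{j>i}\big(\norm{\xi_i-f_i}_1\norm{f_j}_0+\norm{f_i}_1\norm{\xi_j}_0\big)\le T^C\delta .
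\]
Sum over $i$ and take Fourier coefficients.
\end{proof}

Let $G$ be $\cH$ or one of our subgroups of $\Lambda$, and let $X\subset\ZZ^N\setminus0$ be $G$-invariant. A \emph{solution for $(G,X)$} is a map $b:X\to\CC^N$, supported in a moderate ball, such that
\[
c(s)\approx b-sb\quad\text{on }X,\qquad s\in S\cap G.
\]
The same relation then holds for each fixed element of $G$. Solutions on finitely many disjoint invariant sets can be added.

\begin{lemma}\label{le:ext}
Let $G\subset\Lambda$. Assume that $G$ fixes no point of $X$, or that $G=\Lambda$.
\begin{enumerate}
\item If $\abs{\phi-s\phi}\le\eta$ on $X$ for all $s\in S\cap G$, and $\abs\phi\le\eta$ outside a moderate ball, then $\abs\phi\le T^C\eta$ on $X$.
\item If $G\lhd G'$ and $X$ is $G'$-invariant, then a solution for $(G,X)$ is a solution for $(G',X)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) If $sv\neq v$, the $s$-orbit of $v$ is infinite. By counting, it leaves the ball within a moderate time in each direction, and Lemma \ref{le:two} applies. A point fixed by $\Lambda$ can occur only in case (III). There Lemma \ref{le:A} gives $\abs{\phi(v)}\le C\eta$.

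(2) Put $c'(g)=c(g)-b+gb$. For $g\in S\cap G'$ and $s\in S\cap G$, \eqref{e:coc} gives
\[
c'(s)+s\,c'(g)\approx c'(g)+g\,c'(g^{-1}sg).
\]
Thus $s\,c'(g)\approx c'(g)$, and (1) gives $c'(g)\approx0$.
\end{proof}

\begin{proposition}\label{po:12}
There is a solution for $(\Lambda,X_1\cup X_2)$.
\end{proposition}
\begin{proof}
Let $G$ be one of the $U_j$, and let $X$ be $G$-invariant. Suppose that for each $G$-orbit $O\subset X$ meeting $B_T$ there is a moderate element $t$ normalizing $G$ such that
\begin{equation}\label{e:esc}
t^{-1}O\cap B_T=\emptyset,\quad\text{and $t^{-1}st$ has moderate length in $G$ for }s\in S\cap G,
\end{equation}
with constants independent of $O$. Then $c(t^{-1}st)\approx0$ on $t^{-1}O$ by Lemma \ref{le:word}. From
\[
c(s)+s\,c(t)\approx c(t)+t\,c(t^{-1}st)
\]
we get $c(s)\approx c(t)-s\,c(t)$ on $O$. Define $b$ on $O$ as $c(t)$, cut off outside a suitable moderate ball. Put $b=0$ on orbits that miss $B_T$. This is a solution for $(G,X)$.

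For $(U,X_1)$, condition \eqref{e:esc} holds with $t=a^n$, $n=\lceil C\log T\rceil$, by Lemma \ref{le:X1} and (F2).

Let $X_{2,j}$ be the set of points of $X_2$ whose second jump is $j$. For a $U_{j-1}$-orbit $O\subset X_{2,j}$, the sets $t_j^{-n}O$ are disjoint. So one of them, with $0\le n\le(3T)^N$, misses $B_T$. By (F3), condition \eqref{e:esc} holds for $(U_{j-1},X_{2,j})$. Because of the first jump, $U_{j-1}$ fixes no point of $X_{2,j}$. Lemma \ref{le:ext} therefore gives a solution for $(U,X_{2,j})$.

Add these solutions, and apply Lemma \ref{le:ext} to $U\lhd\Lambda$.
\end{proof}

\begin{proposition}\label{po:0}
There is a solution for $(\Lambda,X_0)$.
\end{proposition}
\begin{proof}
Let $\phi$ equal $c(a)$ on $X_0\cap B_T$ and vanish elsewhere. Define the pointwise finite sums
\[
b^+=\sum_{j\ge0}a^j\phi,\qquad b^-=-\sum_{j<0}a^j\phi,\qquad\Phi=b^+-b^-.
\]
The obstruction $\Phi$ vanishes on every $a$-orbit that misses $B_T$.

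\smallskip
\noindent\textbf{Step 1}: \emph{Almost invariance.} Let $g\in S$, let $w\in X_0$ be moderate with $agw=gaw$, and put $v=gw$. We claim that
\begin{equation}\label{e:pm}
c(g)(v)\approx(b^\pm-gb^\pm)(v),\qquad\text{and hence}\qquad\Phi(v)\approx(g\Phi)(v).
\end{equation}
Let $\lambda=g^{-1}a^{-1}ga\in\Lambda$. Take a moderate ball $B\supset B_T$ outside which $c(\lambda^{\pm1})\approx0$. By \eqref{e:a} and Lemma \ref{le:growth}, there is $n=O(\log T)$ such that $a^jw$, $a^jv$ and $g^{-1}a^jv$ lie outside $B$ for all $\abs j\ge n$. By Lemma \ref{le:word}, $b^\pm\approx c(a^{\pm n})$ at $v$ and at $w$. For $m=\pm n$,
\[
c(g)+g\,c(a^m)\approx c(a^m)+a^mc(a^{-m}ga^m).
\]
So it suffices to show that $c(a^{-m}ga^m)(a^{-m}v)\approx0$.

Since $\Lambda/U$ is abelian,
\[
a^{-m}ga^m=g\,(g^{-1}ag)^{-m}a^m=g\lambda^mu
\]
with $u\in U$. By (F2), $u$ has moderate length in $U$. Now $\lambda w=w$, and $\Lambda$ acts on $X_0$ through an abelian group. Hence the point
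\[
v'=g^{-1}a^{-m}v=(g^{-1}ag)^{-m}w
\]
is fixed by $\lambda$ and by $U$. As $v'\notin B$, Lemma \ref{le:word} gives $c(\lambda^m)(v')\approx0$ and $c(u)(v')\approx0$. Also $c(g)(a^{-m}v)\approx0$. The claim follows from \eqref{e:coc}.

\smallskip
\noindent\textbf{Step 2}: \emph{$\Phi\approx0$ at moderate points.} Suppose $v\in Z_i$, so that we are in case (I) or (III). Each $k\in S\cap K_{Z_i}$ fixes $v$ and $av$. By \eqref{e:pm}, $\Phi(v)\approx\bar k\Phi(v)$. These $\bar k$ have no common nonzero fixed vector, so $\Phi(v)\approx0$.

For other $v$, use Lemma \ref{le:X0} with $T$ replaced by a fixed power of $T$. The sequence $\Phi(t^jv)$ vanishes at $j=p$ and $j=q$. By \eqref{e:pm} and Lemma \ref{le:two}, $\Phi(v)\approx0$.

\smallskip
\noindent\textbf{Step 3}: \emph{Cutting off.} Let $J\subset X_0$ be the set of points whose forward and backward $a$-orbits both meet $B_T$. By Lemma \ref{le:growth}, two visits to $B_T$ are $O(\log T)$ steps apart. So $J$ lies in a moderate ball. Outside $J$ one of $b^\pm$ vanishes, and hence $\abs{b^+}\le\abs\Phi$. Thus $b=1_Jb^+$ satisfies $b\approx b^+$ at moderate points.

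For $g\in S\cap\Lambda$, \eqref{e:pm} applies at all moderate points and gives $c(g)\approx b-gb$ there. Outside a large enough moderate ball, both sides are $\approx0$.
\end{proof}

\section{Construction of the approximate solution on $D$}\label{s:in}

This section is needed only in case (III), so $\omega=1$. We use the following consequence of the theory of linear forms in logarithms \cite{BW}. For fixed nonzero algebraic numbers $\lambda,\mu$ there is $C$ such that, for all integers $m,n$,
\begin{equation}\label{e:baker}
\lambda^m\mu^n\ne1\quad\Longrightarrow\quad\abs{\lambda^m\mu^n-1}\ge(2+\abs m+\abs n)^{-C}.
\end{equation}

\begin{proposition}\label{po:D}
There is a solution for $(\Lambda,(D\cap\ZZ^N)\setminus0)$.
\end{proposition}
\begin{proof}
For a finitely generated group $G$, finitely many relations cut out the space of cocycles $Z^1(G,\CC^N)$ in $(\CC^N)^{S\cap G}$. So if $G$ fixes $v$, then by \eqref{e:coc} the tuple $(c(k)(v))_{k\in S\cap G}$ is $\approx$ its orthogonal projection $\zeta_v\in Z^1(G,\CC^N)$. For $\abs v>T$ we take $\zeta_v=0$ instead. Since $H^1(\Lambda,\CC^N)=0$, this gives a solution on the points fixed by $\Lambda$.

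The group $\Lambda/K_0$ is nilpotent. Choose normal subgroups $K_0\subset K_1\subset\dots\subset\Lambda$ with $K_j=\langle K_{j-1},z_j\rangle$ and $z_j$ central modulo $K_{j-1}$. Fix $j$, and put $G=K_{j-1}$ and $z=z_j$. It suffices to find a solution on the $\Lambda$-invariant set $X$ of points of $D\cap\ZZ^N$ that are fixed by $G$ but not by $z$. By Lemma \ref{le:nu},
\begin{equation}\label{e:lin}
\abs n\le C\abs{z^nv-v},\qquad v\in X.
\end{equation}
Moderate powers of generators of $\Lambda$ send moderate points of $X$ to moderate points.

\smallskip
\noindent\textbf{Step 1}: \emph{Reduction to $G$-fixed coefficients.} For $k\in S\cap G$ and $s\in S\cap\Lambda$,
\begin{equation}\label{e:ks}
c(k)+k\,c(s)\approx c(s)+s\,c(s^{-1}ks).
\end{equation}
With $s=z$ this says $[\zeta_{zv}]\approx z[\zeta_v]$ for the natural action of $z$ on the finite dimensional space $H^1(G,\CC^N)$. Lemma \ref{le:two} gives $[\zeta_v]\approx0$. So there is a solution $b_1$ for $(G,X)$, supported in $B_T$, with $\abs{b_1}\le C\norm R_0$.

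Put $c'(s)=c(s)-b_1+sb_1$. By \eqref{e:ks}, $(I-\bar k)c'(s)\approx0$. Hence $c'(s)\approx\phi_s$, where $\phi_s$ takes values in $(\CC^N)^G$, is supported in $B_{CT}$, and satisfies $\abs{\phi_s}\le C\norm R_0$. On maps $X\to(\CC^N)^G$, the element $z$ commutes with $\Lambda$. Since $zs\in szG$, \eqref{e:coc} gives
\begin{equation}\label{e:comm}
(1-z)\phi_s\approx(1-s)\phi_z.
\end{equation}
We need $b_2$, supported in a moderate ball, with $\phi_s\approx b_2-sb_2$. By \eqref{e:weights} we may assume that all $\phi_s$ take values in one $E_\chi$.

\smallskip
\noindent\textbf{Step 2}: \emph{Summing along $z$.} If $\abs{\chi(z)}<1$, take $b_2=\sum_{0\le n<T}z^n\phi_z$. If $\abs{\chi(z)}>1$, take $b_2=-\sum_{-T\le n<0}z^n\phi_z$. Summing \eqref{e:comm} leaves a boundary term of size at most $Ce^{-\kappa T}\norm R_0$. This is $\approx0$ by \eqref{e:delta}.

Now let $\abs{\chi(z)}=1$. Put
\[
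b^+=\sum_{n\ge0}z^n\phi_z,\qquad b^-=-\sum_{n<0}z^n\phi_z,\qquad\Phi=b^+-b^-.
\]
At a moderate point only moderate $n$ contribute, by \eqref{e:lin}, and $\bar z^n|_{E_\chi}$ grows polynomially. Summing \eqref{e:comm}, we find at moderate points
\[
\phi_s\approx b^\pm-sb^\pm,\qquad\Phi\approx s\Phi,\qquad\abs\Phi\le T^C\norm R_0 .
\]
Also $z\Phi=\Phi$, and $\Phi$ vanishes on $z$-orbits that miss $B_{CT}$. It is enough to show that $\Phi(v)\approx0$ for moderate $v$. Then we cut off $b^+$ as in Step 3 of Proposition \ref{po:0}, using \eqref{e:lin} to bound $J$.

\smallskip
\noindent\textbf{Step 3}: \emph{The obstruction.} Suppose $\abs{\chi(s)}>1$ for some $s\in S\cap\Lambda$. Then $\Phi(v)\approx\bar s^{-n}\Phi(s^nv)\approx0$ for $n=\lceil T\rceil$. So assume that $\abs\chi=1$. If for some $s$ the $z$-orbits of the points $s^nv$ are distinct, then counting and Lemma \ref{le:two} give $\Phi(v)\approx0$.

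Otherwise, for each $s\in S\cap\Lambda$ there are $p$ and $q>0$ with $s^qv=z^pv$. Let $\nu:\Lambda\to\ZZ$ be given by Lemma \ref{le:nu}, and put $m=\nu(z)$. Then $q\nu(s)=pm$, and so $m\ne0$. The element
\[
h_s=s^mz^{-\nu(s)}
\]
fixes $v$, because its $q$-th power does. The integers $m$ and $\nu(s)$ are moderate, and $\abs\chi=1$. Therefore $\bar h_s|_{E_\chi}$ has moderate norm and $\Phi(v)\approx\bar h_s\Phi(v)$. If $\chi(h_s)\ne1$ for some $s$, then \eqref{e:baker} and Cramer's rule show that $(I-\bar h_s)^{-1}$ has moderate norm on $E_\chi$. Again $\Phi(v)\approx0$.

It remains to exclude $\chi(h_s)=1$ for all $s$. In that case $\chi^m=\chi(z)^\nu$. On $K=\ker\nu$ the values of $\chi$ are then roots of unity, hence equal to $1$. The group $\Lambda_v\langle z\rangle$ contains $G$ and all the $s^m$. It has finite index in $\Lambda$, since $\Lambda/G$ is nilpotent. Thus $\Lambda_v$ has finite index in $K$, and $\Lambda_v=K$ by Lemma \ref{le:nu}.

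Write $\Lambda=K\rtimes\langle t\rangle$. The $K$-fixed frequency $v$ has an infinite $t$-orbit. A common eigenvector of $\Lambda$ in $E_\chi$ is fixed by $K$, and its eigenvalue for $\bar t$ has modulus one. This contradicts (b).
\end{proof}

\section{The new error and the iteration}\label{s:KAM}

\begin{proposition}\label{po:split}
There are an integer $M\ge2$ and $T_*\geq2$, depending only on $\alpha$, with the following property. Let $T\ge T_*$ and let $\norm R_1$ be small. Then there are real trigonometric polynomials $\Omega$ and $\Theta\in\cA$ of degree at most $T^M$, and a cocycle $\tau\in Z^1(\cH,\RR^N)$ which is zero except in case \textup{(II)}, such that
\begin{align}
\norm{R_s-\tau_s-(1-s_*)(\Omega+\Theta)}_0&\le T^C\delta+C_rT^{N-r}\norm R_r,&&r>N,\label{e:s1}\\
\abs{\tau_s}+\norm\Omega_r&\le C_rT^C\min\{\norm R_r,\norm F_r\},&&r\ge0,\label{e:s2}\\
\norm\Theta_0&\le T^C(\norm R_0+\delta).\label{e:s3}
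\end{align}
\end{proposition}
\begin{proof}
Propositions \ref{po:12}, \ref{po:0}, \ref{po:D} and Lemma \ref{le:ext} give a solution $b$ for $(\cH,\ZZ^N\setminus0)$. It is supported in some $B_{T^M}$, and $\abs b\le T^C(\norm R_0+\delta)$.

Finitely many relations cut out $Z^1(\cH,\RR^N)$. For each of them, the composition in the proof of Lemma \ref{le:word} is a small integer translation, hence the identity. Taking means, we get $\widehat{R_s}(0)\approx\tau_s$ for a cocycle $\tau$ with $\abs{\tau_s}\le C\norm R_0$. In case (II) put $b(0)=0$. In the other cases write $\tau_s=(I-\bar s)b(0)$ with $\abs{b(0)}\le C\norm R_0$, and replace $\tau$ by $0$.

Let $v\in B_{T^M}\setminus D$. Choose $g\in\{a_i^{\pm1}\}$ such that $v\notin Q(g)$ and
\begin{equation}\label{e:poly}
\abs{g^{-j}v}\ge C^{-1}(1+j)^{-N}\abs v,\qquad j\ge0.
\end{equation}
One of the two signs works, as we see by splitting $v$ into its contracting and non-contracting parts. By Lemma \ref{le:growth}, $g^{-n}v\notin B_{T^M}$ for $n=\lceil C\log T\rceil$. Therefore
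\begin{equation}\label{e:tame}
b(v)=\sum_{j=0}^{n-1}\big(g^j(b-gb)\big)(v)\approx\sum_{j=0}^{n-1}\big(g^jc(g)\big)(v).
\end{equation}
If $\abs v>T^2$ and $T\ge T_*$, the last sum involves only frequencies outside $B_T$, so $b(v)\approx0$. If $\abs v\le T^2$, let $\widehat\Omega(v)$ be that sum. By \eqref{e:poly},
\[
\abs v^r\abs{\widehat\Omega(v)}\le C_rT^C(\log T)^{Nr}\norm R_r\le C_r'T^{C+1}\norm R_r .
\]

In cases (I) and (II) put $\widehat\Omega(0)=b(0)$ and $\Theta=0$. In case (III), fix a linear map $P$ such that
\[
P\big(((I-\bar k)w)_{k\in S\cap K_0}\big)-w\in E_0\otimes\CC\qquad\text{for all }w\in\CC^N.
\]
For $v\in D\cap B_T$ put $\widehat\Omega(v)=P\big((\widehat{R_k}(v))_{k\in S\cap K_0}\big)$. In all cases the remaining coefficients of $\Omega$ are zero. On $D$ we have $\widehat{R_k}(v)\approx(I-\bar k)b(v)$. So $b(v)-\widehat\Omega(v)$ is $\approx$ its orthogonal projection to $E_0\otimes\CC$. Let $\widehat\Theta(v)$ be this projection.

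Now $b\approx\widehat\Omega+\widehat\Theta$ everywhere. Sum the coefficients over $B_{CT^M}$, and estimate the tail of $R$ outside this ball. This gives \eqref{e:s1}, \eqref{e:s3}, and the bound by $\norm R_r$ in \eqref{e:s2}. The formulas for $\Omega$ are unchanged when $R$ is replaced by $F$, since $\widehat{F_s}=\widehat{R_s}$ outside $D$ and $F_k=R_k$ for $k\in K_0$. This gives the bound by $\norm F_r$. Finally, take real parts.
\end{proof}

We use the standard tame estimates \cite[II.2]{H}. If $\norm u_1$ and $\norm w_1$ are small and $r\geq1$, then $(I+u)^{-1}-I$ and $(I+u)\circ(I+w)-I$ have $C^r$ norms at most $C_r(\norm u_r+\norm w_r)$.

\begin{proposition}\label{po:step}
There is an integer $\sigma>M$ with the following property. Let $T\ge T_*$ and $T^\sigma\norm R_1\le1$. Then there are a diffeomorphism $H$ and a reference action $\beta'$ such that the error $R'$ of $H^{-1}\widetilde\alpha H$ relative to $\beta'$ satisfies
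\begin{align}
\norm{R'}_1&\le C_rT^\sigma\big(\norm R_1^{4M}+T^{-r}\norm R_r\big),&&r\ge N+2,\label{e:k1}\\
\norm{R'}_r+\norm{H-I}_r&\le C_rT^\sigma\big(\norm R_r+T^{Mr}\norm R_1\big),&&r\ge1.\label{e:k2}
\end{align}
\end{proposition}
\begin{proof}
Put $\varepsilon=\norm R_1$ and $\theta_r=T^{-r}\norm R_r$. Write $\lesssim$ for an inequality up to a factor $C_rT^C$, with $C$ independent of $r$. Keeping $T$ fixed, we construct conjugates of $\widetilde\alpha$ with errors $R^{(j)}$, $1\le j\le4M$, and maps $\Theta_j\in\cA$ of degree at most $T^M$. With $F^{(j)}_s=R^{(j)}_s-(1-s_*)\Theta_j$, they will satisfy
\begin{equation}\label{e:ind}
\norm{R^{(j)}}_r\lesssim\norm R_r,\qquad\norm{\Theta_j}_0\lesssim\varepsilon,\qquad\norm{F^{(j)}}_1\lesssim\varepsilon^j+\theta_r.
\end{equation}
The first bound is for $r\ge1$ and the last for $r\ge N+2$. The number of steps is fixed. So all the smallness conditions needed below hold once $\sigma$ is large.

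Start with $R^{(1)}=R$ and $\Theta_1=0$. Given \eqref{e:ind}, apply Proposition \ref{po:split} to $R^{(j)}$ with $\Theta_0=\Theta_j$. The first two bounds in \eqref{e:ind} give $\norm{F^{(j)}}_1\lesssim\varepsilon$. Hence \eqref{e:delta} gives both $\delta\lesssim\varepsilon$ and $\delta\lesssim\varepsilon^{j+1}+\theta_r$.

Conjugate by $I+\Omega$, replace $\beta$ by $\beta+\tau$, and put $\Theta_{j+1}=\Theta$. Then
\[
I+R_s^{(j+1)}=(I+\Omega)^{-1}\circ(I+R_s^{(j)})\circ(I+s_*\Omega)\circ(I-\tau_s).
\]
The first two bounds in \eqref{e:ind} for $j+1$ follow from \eqref{e:s2} and \eqref{e:s3}. The $C^0$ distance from $R_s^{(j+1)}$ to $R_s^{(j)}-\tau_s-(1-s_*)\Omega$ is at most
\[
C\big(\norm\Omega_1+\abs{\tau_s}\big)\big(\norm{R^{(j)}}_1+\norm\Omega_1+\abs{\tau_s}\big)\lesssim\norm{F^{(j)}}_1\norm{R^{(j)}}_1\le\delta.
\]
By \eqref{e:s1}, $\norm{F^{(j+1)}}_0\lesssim\varepsilon^{j+1}+\theta_r$. The coefficients of $F^{(j+1)}$ and $R^{(j+1)}$ agree outside $B_{CT^M}$. Hence
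\[
\norm{F^{(j+1)}}_1\le T^C\norm{F^{(j+1)}}_0+C_rT^{N+1-r}\norm{R^{(j+1)}}_r ,
\]
which completes the induction.

Finally let $\Theta=\Theta_{4M}$ and $F=F^{(4M)}$, and conjugate by $I+\Theta$. By Lemma \ref{le:A}, its inverse is $I-\Theta$, and the new error is exactly
\[
R'_s(x)=F_s(y)+\Theta(x)-\Theta\big(x+F_s(y)\big),\qquad y=x+(s_*\Theta)(x).
\]
Since $\norm\Theta_2\le1$, we get $\norm{R'}_1\le C\norm F_1$, which proves \eqref{e:k1}. Estimate \eqref{e:k2} follows from the tame estimates and $\norm\Theta_r\lesssim T^{Mr}\varepsilon$.
\end{proof}

\begin{proposition}\label{po:rigid}
In cases \textup{(I)} and \textup{(III)}, $\alpha$ is locally rigid. In case \textup{(II)}, the conclusion of Theorem \ref{th:1}(2) holds.
\end{proposition}
\begin{proof}
Put $q=2M$, $p=3\sigma$ and $l=\max\{N+2,\,2(qp+2\sigma+1)\}$. Take $T_0$ large and $T_{n+1}=T_n^q$. Assume $\norm R_l\le T_0^{-p}$. Apply Proposition \ref{po:step} successively with $T=T_n$. Let $H_n$ be the conjugacies, and let $\varepsilon_{n,r}$ be the $C^r$ norm of the error before step $n$. We claim that
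\[
\varepsilon_{n,1}\le T_n^{-p},\qquad\varepsilon_{n,l}\le T_n^{l/2+\sigma}.
\]
Indeed, if this holds for $n$ and $T_0\ge2C_l$, then
\begin{align*}
\varepsilon_{n+1,1}&\le C_l\big(T_n^{\sigma-2qp}+T_n^{2\sigma-l/2}\big)\le T_{n+1}^{-p},\\
\varepsilon_{n+1,l}&\le2C_lT_n^{Ml+2\sigma}\le T_{n+1}^{l/2+\sigma}.
\end{align*}

For any $r$, the second computation applies as soon as $T_n\ge2C_r$. It gives $\varepsilon_{n,r}=O(T_n^{r/2+\sigma})$. If $\varepsilon_{n,1}=O(T_n^{-p'})$ with $p'\ge p$, then \eqref{e:k1} with large $r$ gives $\varepsilon_{n,1}=O(T_n^{-3p'/2})$. So $\varepsilon_{n,1}$ decays faster than every power of $T_n$. By interpolation so does each $\varepsilon_{n,r}$, and by \eqref{e:k2} so does each $\norm{H_n-I}_r$.

Moreover, $\sum\norm{H_n-I}_1\le2C_1\sum T_n^{-1}$ is small. Hence $H_0\circ\dots\circ H_n$ converges in $C^\infty$ to a diffeomorphism. It conjugates $\widetilde\alpha$ to the limit of the reference actions.
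\end{proof}

\section{Nontrivial deformations}\label{s:def}

In this section $\cH$ is any finitely generated group. The nonlinear deformations are a version of bending \cite{JM,F2}. In the skew product case they resemble the examples of de la Llave \cite{dlL}.

\begin{lemma}\label{le:H1}
If $H^1(\cH,\RR^N)\ne0$, then $\alpha$ is not locally rigid.
\end{lemma}
\begin{proof}
Let $\tau$ be a cocycle that is not a coboundary. If the action $x\mapsto\bar gx+\varepsilon\tau_g$ is conjugate to $\alpha$, it has a fixed point. Then $(\varepsilon\tau_s)_{s\in S}$ lies in the closed subtorus $\{(x-\bar sx)_{s\in S}:x\in\TT^N\}$. The tangent space of this subtorus is the space of coboundaries. So this is impossible for small $\varepsilon\ne0$.
\end{proof}

We will detect nontrivial deformations by two tests.

\begin{lemma}\label{le:test}
Let $f$ be $C^\infty$ conjugate to $\bar t$.
\begin{enumerate}
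\item If $f$ covers a diffeomorphism of a quotient torus, then the latter has Jacobian $\pm1$ at its fixed points.
\item Suppose $f=(I+\xi)\circ\bar t$, where the trigonometric polynomial $\xi$ is tangent to a $\bar t$-invariant subtorus and invariant under translation by it. Put $\Phi=\sum_{n\in\ZZ}t^n\widehat\xi$. If $v\notin Q(t)$, then $\Phi(v)=0$. If $v$ has an infinite $t$-orbit, then $\Phi(v)$ has no component in the neutral subspace of $\bar t$, that is, for eigenvalues of modulus one.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The map $f$ preserves a continuous positive density, and hence so does its quotient.

(2) Let $H\circ f=\bar t\circ H$. The linear part of $H$ commutes with $\bar t$, so we may assume $H=I+u$. Then $\xi+u\circ(I+\xi)=t_*u+\mathrm{const}$. Averaging over the subtorus gives $\xi=t_*u_0-u_0+\mathrm{const}$ with $u_0$ smooth. So the sum defining $\Phi(v)$ telescopes. If $v\notin Q(t)$, the boundary terms tend to zero by Lemma \ref{le:growth}. Along any infinite orbit, $\abs{t^nv}$ grows at least linearly. This suffices on the neutral subspace, where $\bar t^n$ grows polynomially.
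\end{proof}

For subspaces $Z\subset\QQ^N$ and $E\subset\RR^N$, let $\pi:\TT^N\to Y$ be the quotient with character group $Z\cap\ZZ^N$. Let $\mathcal V(Z,E)$ be the space of vector fields $\phi\circ\pi$ with $\phi\in C^\infty(Y,E)$. Such a field projects to $Y$. It commutes with every element of $\cH$ that fixes $Z$ and $E$ pointwise.

\begin{lemma}\label{le:b}
If \textup{(b)} fails for $\cH'=K\rtimes\langle t\rangle$, then $\alpha|_{\cH'}$ is not locally rigid.
\end{lemma}
\begin{proof}
Here $t$ has infinite order. Let $\psi$ be the time $\varepsilon$ map of $\xi\in\mathcal V(Z,E)$. Keeping $\alpha$ on $K$ and replacing $\bar t$ by $\psi\circ\bar t$ defines an action. It tends to $\alpha$ in $C^\infty$ as $\varepsilon\to0$.

If $\langle Z,E\rangle\ne0$, choose $\xi$ whose projection vanishes at $0\in Y$ and has nonzero divergence there. Apply Lemma \ref{le:test}(1).

Otherwise $\psi=I+\varepsilon\xi$. If the first part of (b) fails, take an integer vector $v\in Z\setminus Q(t)$ and $w\in E\setminus0$. If the second part fails, take an integer vector $v\in Z$ with infinite orbit and a nonzero neutral vector $w\in E$. For the field $e_vw$ we have $\Phi(v)=w$. So its real or its imaginary part fails the test in Lemma \ref{le:test}(2).
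\end{proof}

For Theorem \ref{th:1} we must deform $\cH$ itself, and not just a finite index subgroup.

\begin{proposition}\label{po:K}
If $\alpha$ is ergodic and $(\mathfrak K)$ fails, then $\alpha$ is not locally rigid.
\end{proposition}
\begin{proof}
Choose a rank-one subspace $Z$ with $E=(\RR^N)^{K_Z}\ne0$. Enlarging $Z$ enlarges $E$, so we may take $Z$ maximal. Let $\cH'$ be its stabilizer, and let $G=\cH'/K_Z$. By ergodicity, the virtually cyclic group $G$ is infinite, and its elements of infinite order have no root of unity as an eigenvalue on $Z$.

\smallskip
\noindent\textbf{Step 1}: \emph{Different translates of $Z$ do not interact.} Let $gZ\ne Z$. Take a finite index subgroup that acts on both $Z$ and $gZ$ through cyclic groups. It contains an element $k$ that is trivial on $gZ$ and not on $Z$, since otherwise $Z+gZ$ would be a rank-one subspace. Then $k-1$ is invertible on $Z$, while $k$ fixes $gZ$ and $\bar gE$ pointwise. Hence
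\begin{equation}\label{e:orth}
Z\cap gZ=0,\qquad\langle Z,\bar gE\rangle=0 .
\end{equation}
In particular, fields in $\mathcal V(gZ,\bar gE)$ commute with fields in $\mathcal V(hZ,\bar hE)$ whenever $gZ\ne hZ$.

\smallskip
\noindent\textbf{Step 2}: \emph{Bending.} The quotient of $G$ by its maximal finite normal subgroup $G_0$ is infinite cyclic or infinite dihedral. So $G$ acts on a simplicial line $L$, without inversions, with one orbit of edges and with edge stabilizer $G_0$. Fix an oriented edge $\mathbf e$. The group $\cH$ acts on $\cH\times_{\cH'}L$, a finite union of lines indexed by the translates of $Z$.

Let $\xi\in\mathcal V(Z,E)$ be $G_0$-invariant, with time $\varepsilon$ map $\psi$. Label the oriented edge $g\mathbf e$ by $\bar g\psi\bar g^{-1}$, and its reverse by the inverse map. Let $\mathbf o,\mathbf o'$ be two choices of one vertex on each line. Let $\Psi(\mathbf o,\mathbf o')$ be the product of the labels along the paths from $\mathbf o$ to $\mathbf o'$. Labels on different lines commute by Step 1. Thus
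\[
\Psi(\mathbf o,\mathbf o')\Psi(\mathbf o',\mathbf o'')=\Psi(\mathbf o,\mathbf o''),\qquad\bar g\Psi(\mathbf o,\mathbf o')\bar g^{-1}=\Psi(g\mathbf o,g\mathbf o').
\]
So $\widetilde\alpha(g)=\Psi(\mathbf o,g\mathbf o)\circ\bar g$ is an action. It tends to $\alpha$ in $C^\infty$ as $\varepsilon\to0$.

\smallskip
\noindent\textbf{Step 3}: \emph{Choice of $\xi$.} Let $G^+\subset G$ be the subgroup preserving the orientation of $L$. Choose $t\in\cH'$ that generates an infinite normal subgroup of $G$ and translates $L$ in the direction of $\mathbf e$. Elements of $G\setminus G^+$ conjugate $t$ to $t^{-1}$. A nonconstant integer polynomial has a root modulo infinitely many primes. So for some prime $p$, the element $t$ has an eigenvector with eigenvalue different from $\pm1$ on $Z\cap\ZZ^N$ modulo $p$. By duality, it also has one on the $p$-torsion of $Y$. No element of $G\setminus G^+$ fixes such an eigenvector.

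Suppose $\langle Z,E\rangle\ne0$. Let $y\in Y$ be such a $p$-torsion point. The finite sets $G^+y$ and $(G\setminus G^+)y$ are disjoint. Choose $\xi$ whose projection to $Y$ vanishes on both sets, with divergence $1$ on the first and $0$ on the second. Average it over $G_0$. By \eqref{e:orth}, labels on the other lines cover the identity of $Y$. Hence $\widetilde\alpha(t^{p-1})$ covers a map that fixes $y$ and has Jacobian $\pm e^{m\varepsilon}$ there, with $m\ge1$. Lemma \ref{le:test}(1) excludes a smooth conjugacy.

Suppose $\langle Z,E\rangle=0$. By \eqref{e:orth}, all the fields $g_*\xi$ are tangent to the subtorus annihilated by the translates of $Z$, and are invariant under it. So $\widetilde\alpha(t)=(I+\varepsilon\xi')\circ\bar t$, where $\xi'$ is the signed sum of the fields on the edges from $\mathbf o$ to $t\mathbf o$.

Choose $v\in Z\cap\ZZ^N$ which reduces to an eigenvector as above and avoids the fixed spaces of the nontrivial elements of $G_0$. Its stabilizer in $G$ is finite and lies in $G^+$, hence in $G_0$, and so is trivial. Take $w\in E\setminus0$, and consider the complex field $\xi=\sum_{\gamma\in G_0}\gamma_*(e_vw)$. By \eqref{e:orth}, only the line $L$ contributes to $\xi'$ at frequencies in $Z\setminus0$. Therefore
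\[
\sum_{n\in\ZZ}(t^n\widehat{\xi'})(v)=\sum_{\gamma\in G}\pm\widehat{\gamma_*(e_vw)}(v)=w\ne0 .
\]
For the real or the imaginary part of $\xi$, Lemma \ref{le:test}(2) excludes a smooth conjugacy.
\end{proof}

\section{Proofs of the main results, and examples}\label{s:proofs}

\begin{proof}[Proof of Theorem \ref{th:1}]
Sufficiency in (1), and statement (2), are cases (I) and (II) of Proposition \ref{po:rigid}. Necessity in (1) follows from Lemma \ref{le:H1} and Proposition \ref{po:K}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:2}]
For sufficiency, apply case (III) of Proposition \ref{po:rigid} to each finite index subgroup. Necessity follows from Lemmas \ref{le:H1} and \ref{le:b}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
(1) On a rank-one factor, some $A^iB^j$ with $(i,j)\ne0$ would act trivially. So there is no such factor, and Theorem \ref{th:1} applies.

(2) For a finite dimensional representation of a nilpotent group, $H^0$ vanishes if and only if $H_0$ does, and then $H^1$ vanishes as well \cite{R}. Applied to $\cH$, this gives $H^1(\cH,\RR^N)=0$. Applied to $K_\pi$, it shows that every rank-one factor violates $(\mathfrak K)$.

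(3) The subgroup $\langle A_1\rangle$ is central and ergodic. Since $A_1-I$ is invertible, $H^1(\cH,\RR^N)=0$. On a rank-one factor, all nontrivial elements of the cyclic group are ergodic. So its kernel contains positive powers of $A_2,\dots,A_n$. These have the same fixed vectors as the $A_i$, and $(\mathfrak K)$ follows.
\end{proof}

\begin{example}[Locally rigid, with a rank-one Anosov factor]
Let $A\in SL(2,\ZZ)$ be hyperbolic. Let $\cH$ consist of the maps
\[
(x,y)\mapsto(A^ix,\;A^jy+Bx),\qquad i,j\in\ZZ,\ B\in M_2(\ZZ),
\]
of $\TT^2\times\TT^2$. The stabilizer in $M_2(\ZZ)$ of a character that depends on $y$ has corank two. So every rank-one factor depends only on $x$. Its kernel contains all maps with $i=0$, and $(\mathfrak K)$ holds.

After subtracting a coboundary, a cocycle $\tau=(\tau^x,\tau^y)$ vanishes on the subgroup $\{B=0\}$. On $M_2(\ZZ)$, the component $\tau^x$ is then additive and invariant under $B\mapsto AB$, so it vanishes. Next, $\tau^y$ is additive and invariant under $B\mapsto BA^{-1}$, so it vanishes too. By Theorem \ref{th:1}, the action is locally rigid.
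\end{example}

\begin{example}[Higher rank ergodic, not locally rigid]
Let $\cO$ be the ring of integers of a totally real cubic field, and let $\TT^3=(\cO\otimes\RR)/\cO$. For each $\varepsilon\in\RR$, the maps
\[
(x,y)\mapsto(ux+\varepsilon m,\;u^2y+2umx+\varepsilon m^2),\qquad u\in\cO^\times,\ m\in\cO,
\]
define an action of $\cO\rtimes\cO^\times$ on $\TT^6$. For $\varepsilon=0$ it is higher rank ergodic. The cocycle $(m,m^2)$ is not a coboundary, because its first component does not vanish on $\{u=1\}$. By Lemma \ref{le:H1}, the action is not locally rigid. So ``nilpotent'' cannot simply be replaced by ``solvable'' in the main theorem of \cite{W}.
\end{example}

\begin{example}[Locally rigid, not ergodic]
Let $\cO$ be the ring of integers of a real quadratic field. Let $\cH=\cO\rtimes\cO^\times$ act on $\TT^4=((\cO\otimes\RR)/\cO)^2$ by
\[
(x,y)\mapsto(x,\;uy+mx).
\]
A finite index subgroup $\cH'$ contains some $J\rtimes\langle u\rangle$, where $J=n\cO$ and $u$ has infinite order and norm $1$. Every homomorphism $\cH'\to\ZZ$ vanishes on $J$. So the space $Z$ in (b) consists of characters of $x$. On these $\cH$ acts trivially, and (b) holds.

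Since $u-1$ is invertible on $(\RR^4)^J$, property (a) follows once $H^1(J,\RR^4)^u=0$. For an invariant class, the $x$-component is a $u$-invariant homomorphism, hence zero. The $y$-component is then a $2\times2$ matrix in the eigenbasis of $u$, defined modulo diagonal matrices. The element $u$ multiplies its off-diagonal entries by $u^{\pm2}$, so the class vanishes. By Theorem \ref{th:2}, the action is locally rigid, although it preserves every torus $\{x\}\times\TT^2$.
\end{example}

\end{document}
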